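\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\title[Uniqueness of the Taylor cone]{Uniqueness of the Taylor cone: singularities in ElectroHydroDynamic free boundaries without axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\begin{abstract}
We study the singularities of a perfectly conducting liquid subject to surface tension and an electric field, in three dimensions and with no symmetry assumption. We prove that Taylor's circular cone, of half-angle $49.29^\circ$, is the only electrified equilibrium cone whose cross-section is a simple closed curve. If the free surface is Lipschitz and the velocity is bounded, then every singular point which has a tangent cone, or satisfies a weaker one-sided condition, is isolated, and the solution approaches Taylor's at a power rate. In particular the surface of a convex liquid is smooth except for at most six Taylor cones. The proof plays two sharp inequalities against each other, one of Payne--Rayner type for the field and one of Blaschke--Santal\'o type for the curvature.
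\end{abstract}

\maketitle

\section{Introduction}

The pointed tips that appear on electrified liquids were explained in 1964 by G.~I.~Taylor \cite{taylor}. He observed that on a conducting circular cone the electric pressure can balance surface tension for one half-angle only, about $49.3^\circ$. This solution has become the starting point of the theory of electrosprays (see \cite{mora}). Taylor's computation, however, \emph{assumes} that the tip is a circular cone. It does not tell us whether there are tips with oval or polygonal cross-section, or sharp edges, and hence whether his angle has any significance when the nozzle or the electrodes are not axisymmetric. We show here that the equations themselves force the circular shape.

We work with the stationary ElectroHydroDynamic equations in the form given by Smit Vega Garcia, Varvaruca and Weiss \cite{SVW}. An inviscid, irrotational, perfectly conducting fluid occupies a region $F\subset\R^3$, separated from a gas region $G$ by a free surface $\Sigma$. The electric potential $\phi$ and the velocity potential $V$ satisfy
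\begin{equation}\label{ehd}
\begin{aligned}
&\Delta\phi=0\ \text{ in }G,\qquad \Delta V=0\ \text{ in }F,\\
&\phi=0,\qquad \langle\nabla V,\nu\rangle=0,\qquad |\nabla\phi|^2-|\nabla V|^2=\kappa+B\quad\text{on }\Sigma .
\end{aligned}
\end{equation}
Here $B$ is a constant, $\nu$ is the normal pointing into the gas, and $\kappa$ is the sum of the principal curvatures, non-negative when $F$ is convex.

Little is known rigorously about the singularities of \eqref{ehd}. In \cite{SVW} the curvature term is dropped and the solution is taken to be axisymmetric; it is shown that, under a non-degeneracy condition, an injective free boundary curve must be asymptotically a cusp. Du and Zhao \cite{DZ} treat a planar version with gravity, again without surface tension. When surface tension is present the natural energy of a charged drop has no minimisers \cite{GNR,MN}, so the regularity theory for minimisers is not available. Huang and Karakhanyan \cite{HK} study the Dirichlet--Neumann operator for axisymmetric perturbations of Taylor's cone, and Julin and La Manna \cite{JL} give a continuation criterion for smooth time-dependent drops. The work closest to ours is that of Fusco and Julin \cite{FJ} on the related problem for two dielectrics. They prove a regularity theorem for critical interfaces and use it to restrict the angles of critical \emph{circular} cones. We know of no earlier result that determines the shape of a tip without assuming axial symmetry.

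Two explicit solutions, both with $V=0$ and $B=0$, should be kept in mind.

1. Let $U(\theta)=a\,P_{1/2}(\cos\theta)=a\,{}_2F_1(-\frac12,\frac32;1;\sin^2\frac\theta2)$, where $P_{1/2}$ is the Legendre function and $a>0$. This function decreases strictly on $[0,\pi)$, tends to $-\infty$ at $\pi$, and vanishes at $\theta_0=\pi-\alpha_T$, where $\alpha_T\approx49.29^\circ$. We fix $a$ by requiring $U'(\theta_0)^2=\cot\alpha_T$. For a unit vector $e$ put
\begin{equation}\label{taylorsol}
\phi_e(x)=|x|^{1/2}\,U\big(\angle(x,e)\big).
\end{equation}
The fluid region $\{\phi_e<0\}$ and the potential $\max(\phi_e,0)$ form the \emph{Taylor solution with axis $e$}.

2. For a suitable $\alpha$, the band $\{\alpha<\theta<\pi-\alpha\}$ on the unit sphere has first Dirichlet eigenvalue $3/4$. A multiple of its eigenfunction, extended with degree $1/2$, gives a solution in which two fluid cones meet at their vertices. A uniqueness theorem must therefore require the cross-section of $\Sigma$ to be connected.

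At a tip both $\kappa$ and $|\nabla\phi|^2$ are of order $1/|x|$, so bounded forces are of lower order. We shall accordingly consider the problem
\begin{equation}\label{prob}
\Delta\phi=0\ \text{ in }G,\qquad \phi=0\quad\text{and}\quad|\nabla\phi|^2=\kappa+g\ \text{ on }\Sigma,
\end{equation}
where $g$ is any bounded function. This contains \eqref{ehd} when the velocity is bounded, and it also allows for gravity.

Two familiar methods do not apply to \eqref{prob}. In the natural Weiss-type energy, the area and the Dirichlet integral contribute squares of opposite signs to the derivative. The method of moving planes fails as well: where one fluid region touches another from the inside, comparison gives it both the larger curvature and the larger field, and no contradiction results. Indeed, the same boundary condition admits bounded drops which are not spheres \cite{FF}. Our first main result is that cones are nevertheless rigid.

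\begin{theorem}\label{T:cone}
Let $F$ be an open cone with vertex $0$, bounded by the cone over a smooth simple closed curve in the unit sphere. Let $\phi\not\equiv0$ be a homogeneous function solving \eqref{prob} with $g=0$ away from the vertex. Then, up to the sign of $\phi$, this is a Taylor solution.
\end{theorem}

The second main result concerns general solutions. Neither the sign of $\phi$ nor its rate of growth is prescribed, and singular points are not assumed to be isolated.

\begin{theorem}\label{T:main}
Consider a weak solution of \eqref{prob} with Lipschitz free surface, in the sense of Definition~\ref{D:weak}, and let $S$ be its singular set.
\begin{enumerate}
\item $S$ is relatively closed and $\mathcal H^1(S)=0$. Outside $S$ the free surface is $C^{1,\beta}$ for every $\beta<1$, and it is $C^\infty$ in the case of \eqref{ehd}.
\item Suppose that $0\in S$ and that, for one of the two choices of sign,
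\begin{equation}\label{onesided}
\lim_{r\to0}\ r^{-3}\int_{\Sigma\cap B_r}\langle x,\nu\rangle^{\pm}\,dS=0 .
\end{equation}
Then $0$ is an isolated point of $S$. Moreover there is a unit vector $e$ such that, after replacing $\phi$ by $-\phi$ if necessary,
\begin{equation}\label{rate}
|\phi-\phi_e|+|x|\,|\nabla\phi-\nabla\phi_e|=O\big(|x|^{\frac12+\delta}\big)\qquad\text{as }x\to0,\ x\in G,
\end{equation}
where $\delta>0$ is an absolute constant. In particular, on $\Sigma$,
\[
\angle(x,-e)=\alpha_T+O(|x|^\delta),\qquad |x|\,|\nabla\phi|^2=\cot\alpha_T+O(|x|^\delta).
\]
\end{enumerate}
\end{theorem}

Condition \eqref{onesided} holds whenever $\Sigma$ has a tangent cone at $0$. It also holds if one of the two phases is star-shaped with respect to $0$, or if the fluid satisfies a uniform exterior ball condition (Remark~\ref{R:onesided}). It is necessary for \eqref{rate}. For convex fluid regions all the hypotheses, including the bound on the velocity, are automatic, and we obtain a complete description.

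\begin{corollary}\label{C:convex}
Let $F\subset\R^3$ be open and convex, and let \eqref{ehd} hold weakly in an open set $\Omega$. Then $\D F\cap\Omega$ is smooth except for at most six points. At each of them the solution is asymptotic to a Taylor solution as in \eqref{rate}.
\end{corollary}

We do not know whether \eqref{onesided} holds at every singular point of a Lipschitz solution. A counterexample would have to oscillate, with $\langle x,\nu\rangle/|x|$ taking both signs appreciably at arbitrarily small scales. Cusps, unbounded velocities and the formation of tips in time are not treated here.

To prove Theorem~\ref{T:cone} we compare the charge on the cone with the net force acting on it (Section~\ref{S:ineq}). A variant of the Payne--Rayner inequality \cite{PR} bounds the electric force from above by the square of the charge. The Blaschke--Santal\'o inequality bounds the capillary force from below by the square of the integral of $\sqrt\kappa$, with the same constant. In equilibrium the two forces agree and $\sqrt\kappa$ is the charge density, so both inequalities are equalities. In Sections~\ref{S:deg} and~\ref{S:blow} we reduce general singular points to cones, using an $\eps$-regularity theorem and the Alt--Caffarelli--Friedman formula. The rate is proved in Section~\ref{S:conv}, following the scheme of Allard and Almgren \cite{AA} for cones with integrable Jacobi fields. As a by-product we find the sharp slope below which a Lipschitz free surface is regular (Corollary~\ref{C:slope}).

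\section{Notation}

We write $x=(x',x_3)\in\R^2\times\R$. Balls in $\R^3$ and discs in $\R^2$ are denoted by $B_r(x)$ and $B_r'(x')$, and the centre is omitted when it is the origin. The unit sphere is $S^2$, area measure is $dS$, and arclength is $d\ell$. For a real number $t$ we put $t^\pm=\max(\pm t,0)$.

Throughout, $L\ge1$ is fixed and $f:\R^2\to\R$ has Lipschitz constant at most $L$. We set
\[
F=\{x_3<f(x')\},\qquad \Sigma=\{x_3=f(x')\},\qquad G=\{x_3>f(x')\},
\]
so that $\kappa=-\dv A(\nabla f)$ with $A(p)=p/\sqrt{1+|p|^2}$. For $x\in\Sigma$ let
\[
Z_r(x)=B'_r(x')\times(x_3-2Lr,x_3+2Lr),\qquad m(x,r)=\sup_{Z_r(x)}|\phi| .
\]
Unless we say otherwise, constants $C$ depend only on $L$.

\section{Notion of solution and eigenvalue considerations}

Let $Z=Z_R(x^0)$, where $x^0\in\Sigma$ and $0<R\le\infty$. By a \emph{potential} we mean a function $\phi\in C(Z)$ which is harmonic in $G\cap Z$ and vanishes in $Z\setminus G$. We use the following facts about harmonic functions in Lipschitz domains \cite{Dahlberg,JK}. A potential belongs to $W^{1,2}_{\loc}(Z)$, the non-tangential maximal function of $\nabla\phi$ belongs to $L^2_{\loc}(\Sigma\cap Z)$, and at almost every point of $\Sigma\cap Z$ the gradient has a non-tangential limit from $G$, which is normal to $\Sigma$. We denote the length of this limit at $(x',f(x'))$ by $q(x')$.

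Apply the divergence theorem in $G+te_3$ and let $t\to0+$. For $\eta\in C_0^\infty(Z)$ this gives
\begin{align}
\int\eta|\nabla\phi|^2\,dx&=\frac12\int\phi^2\Delta\eta\,dx,\label{energy}\\
\int q^2\,\eta(x',f(x'))\,dx'&=\int\Big(|\nabla\phi|^2\D_3\eta-2\D_3\phi\,\langle\nabla\phi,\nabla\eta\rangle\Big)dx .\label{rellich}
\end{align}
It also shows that $\Delta\phi$ is the measure $q\,dS$ on $\Sigma$ when $\phi\ge0$. From \eqref{energy} and \eqref{rellich},
\begin{equation}\label{qbound}
\int_{B'_r(x')}q^2\le C\,m(x,2r)^2\qquad\text{if }x\in\Sigma,\ Z_{2r}(x)\subset Z .
\end{equation}

\begin{definition}\label{D:weak}
Let $g\in L^\infty(\R^2)$. We call $(f,\phi)$ a \emph{weak solution} of \eqref{prob} in $Z$ if $\phi$ is a potential and
\begin{equation}\label{weak}
-\dv A(\nabla f)=q^2-g
\end{equation}
in the sense of distributions on the base of $Z$. It is a weak solution of \eqref{ehd} if $g=|\nabla V|^2+B$, with non-tangential boundary values, where $\nabla V\in L^\infty(F\cap Z)$ and $\int_F\langle\nabla V,\nabla\eta\rangle=0$ for all $\eta\in C_0^\infty(Z)$. The \emph{singular set} $S$ consists of those points of $\Sigma\cap Z$ which have no neighbourhood where $\Sigma$ is $C^{1,\beta}$ for some $\beta>0$.
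\end{definition}

For a general Lipschitz fluid region the definition is applied locally, after a rotation. If $f(0)=0$, the problem is invariant under the scaling
\begin{equation}\label{scaling}
f_r(x')=\frac{f(rx')}{r},\qquad \phi_r(x)=\frac{\phi(rx)}{r^{1/2}},\qquad g_r(x')=r\,g(rx').
\end{equation}

\begin{lemma}\label{L:compact}
Let $(f_j,\phi_j)$ be weak solutions in $Z_R$ with $f_j(0)=0$ and $\|g_j\|_\infty\to0$, and let the $\phi_j$ be locally uniformly bounded. Then a subsequence converges, locally uniformly and strongly in $W^{1,2}_{\loc}$, to a weak solution $(f,\phi)$ with $g=0$.
\end{lemma}

\begin{proof}
At each point of its boundary the fluid region contains a cone of fixed aperture. Hence bounded families of potentials are locally equicontinuous \cite[Theorem 8.27]{GT}. We may thus assume that $f_j\to f$ and $\phi_j\to\phi$ locally uniformly, and then $\phi$ is a potential for $f$. By \eqref{energy}, $\nabla\phi_j\to\nabla\phi$ strongly in $L^2_{\loc}$. Using \eqref{rellich} with $\eta$ independent of $x_3$ near the graphs, we see that $q_j^2\to q^2$ in distributions. In particular $q_j^2$ is bounded in $L^1_{\loc}$.

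Testing \eqref{weak} with $\eta\,(f_j-f)$, where $0\le\eta\in C_0^\infty(B_R')$, and using the weak convergence of $\nabla f_j$, we obtain
\[
\int\eta\,\langle A(\nabla f_j)-A(\nabla f),\nabla f_j-\nabla f\rangle\,dx'\to0 .
\]
Since $DA(p)\ge(1+L^2)^{-3/2}I$ for $|p|\le L$, it follows that $\nabla f_j\to\nabla f$ in $L^2_{\loc}$. We can now pass to the limit in \eqref{weak}.
\end{proof}

\subsection{Eigenvalue considerations}\label{S:eig}
Let $F$ and $\phi$ be as in Theorem~\ref{T:cone}. Put $K=\overline F\cap S^2$, $D=S^2\setminus K$, $\Gamma=\D D$ and $u=\phi|_D$. Let $n$ be the unit normal to $\Gamma$ in $S^2$ pointing into $K$. Parametrise $\Gamma$ by arclength as $\gamma$, oriented so that $n=\gamma\times\gamma'$. The geodesic curvature $k$ is given by
\begin{equation}\label{frenet}
\gamma''=-\gamma+kn,\qquad n'=-k\gamma',
\end{equation}
and $\kappa=k/|x|$ on the cone.

By unique continuation $\nabla\phi$ does not vanish identically on the cone, so the boundary condition forces $\phi$ to have degree $1/2$. Thus $u$ is a Dirichlet eigenfunction of $D$ with eigenvalue $3/4$. The second eigenvalue of $D$ is at least the second eigenvalue of $S^2$, which is $2$. Therefore $u$ is a first eigenfunction, and after a change of sign it solves, with $\lambda=3/4$,
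\begin{align}
&\Delta_{S^2}u+\lambda u=0\ \text{ and }\ u>0\ \text{ in }D,\qquad u=0\ \text{ on }\Gamma,\label{eig}\\
&|\nabla u|^2=k\ \text{ on }\Gamma.\label{over}
\end{align}

Hopf's lemma and \eqref{over} give $k>0$. This has the following classical consequence. A shortest path in $K$ between two of its points can meet $\Gamma$ only at its ends. It is therefore an arc of a great circle, and being locally minimising it has length at most $\pi$. Hence the cone over $K$ is convex. It contains no line, since it is neither a wedge nor a half-space. In other words, \emph{if $k>0$, then $K$ is convex and lies in an open hemisphere}.

\section{Payne--Rayner and Blaschke--Santal\'o type inequalities}\label{S:ineq}

We keep the notation of Section~\ref{S:eig}. Neither of the next two lemmas uses \eqref{over}. The first combines a Pohozaev identity on the sphere (compare \cite{BPV}) with the level set argument of Payne and Rayner \cite{PR}.

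\begin{lemma}\label{L:PR}
Let $u$ solve \eqref{eig} for some $\lambda>0$. Then for every $p\in S^2$,
\begin{equation}\label{PRineq}
2\pi\int_\Gamma|\nabla u|^2\langle n,p\rangle\,d\ell\le\Big(\int_\Gamma|\nabla u|\,d\ell\Big)^2 .
\end{equation}
If equality holds, then $D$ is a spherical cap centred at $-p$.
\end{lemma}

\begin{proof}
Let $h(x)=\langle x,p\rangle$. On $S^2$ the Hessian of $h$ is $-h$ times the metric, and so
\[
\dv\Big(2\langle\nabla h,\nabla u\rangle\nabla u-(|\nabla u|^2-\lambda u^2)\nabla h\Big)=-2\lambda hu^2 .
\]
As $n$ is the outer normal of $D$, integration gives
\begin{equation}\label{poh}
\int_\Gamma|\nabla u|^2\langle n,p\rangle\,d\ell=-2\lambda\int_Dhu^2\,dS .
\end{equation}

Let $D_t=\{u>t\}$, with area $|D_t|$. Among sets of this area, the integral of $-h$ is largest for the cap centred at $-p$, and up to null sets only for that cap. Computing its value and using the isoperimetric inequality on $S^2$, we find for every regular value $t$ that
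\begin{equation}\label{iso}
-4\pi\int_{D_t}h\,dS\le|D_t|\,(4\pi-|D_t|)\le\mathcal H^1(\D D_t)^2 .
\end{equation}
The function $Q(t)=\lambda\int_{D_t}u\,dS$ is non-increasing. At regular values,
\[
Q(t)=\int_{\D D_t}|\nabla u|\,d\ell,\qquad -Q'(t)=\lambda t\int_{\D D_t}\frac{d\ell}{|\nabla u|},
\]
so that $-(Q^2)'\ge2\lambda t\,\mathcal H^1(\D D_t)^2$ by the Cauchy--Schwarz inequality. Almost every value is regular, and therefore
\[
Q(0)^2\ge-8\pi\lambda\int_0^{\max u}t\int_{D_t}h\,dS\,dt=-4\pi\lambda\int_Dhu^2\,dS .
\]
Together with \eqref{poh} this is \eqref{PRineq}. In the case of equality, \eqref{iso} is an equality for almost every $t$, so these sets $D_t$ are caps centred at $-p$. The same is then true of their union $D$.
\end{proof}

The second inequality is purely geometric. The integral of $\sqrt k$ is the $L_2$-floating area studied by Besau and Werner \cite{BW}, and the point $p$ below is the centre introduced by Gao, Hug and Schneider \cite{GHS}. Combining H\"older's inequality with the Blaschke--Santal\'o inequality is a standard device in affine geometry; see the introduction of \cite{BW}. What we need is the particular right-hand side in \eqref{BSineq}.

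\begin{lemma}\label{L:BS}
Suppose that $k>0$ on $\Gamma$. Then there is $p\in S^2$ such that
\begin{equation}\label{BSineq}
\Big(\int_\Gamma\sqrt k\,d\ell\Big)^2\le2\pi\int_\Gamma k\,\langle n,p\rangle\,d\ell .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the closed convex cone over $K$, and let
\[
\mathcal C^*=\{y:\langle x,y\rangle\ge0\text{ for all }x\in\mathcal C\}
\]
be its dual, which has interior points. For $p\in\mathcal C^*\cap S^2$ consider the plane section $P_p=\{y\perp p:\ p+y\in\mathcal C\}$. Central projection gives
\[
|P_p|=\int_K\langle x,p\rangle^{-3}\,dS .
\]
This is a lower semicontinuous function of $p$. It is finite in the interior of $\mathcal C^*$. It is infinite on $\D\mathcal C^*$, where $P_p$ is an unbounded convex set with interior points. So it attains its minimum at an interior point $p$, and we write $P=P_p$. Differentiating along $S^2$, we get
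\[
0=\int_K\langle x,p\rangle^{-4}\big(x-\langle x,p\rangle p\big)\,dS=\int_Py\,dy .
\]
Thus the convex body $P$ has its centroid at the origin. For such a body the Blaschke--Santal\'o inequality \cite[Section 10.5]{Schneider} states that
\begin{equation}\label{santalo}
|P|\,|P^\circ|\le\pi^2,\qquad\text{where }P^\circ=\{z\perp p:\ \langle y,z\rangle\le1\text{ for all }y\in P\}.
\end{equation}
Note that $-P^\circ=\{z\perp p:\ p+z\in\mathcal C^*\}$.

Since $p$ is interior to both $\mathcal C^*$ and $\mathcal C$, the functions $a=\langle\gamma,p\rangle$ and $b=\langle n,p\rangle$ are positive on $\Gamma$. The boundaries of $P$ and $-P^\circ$ are traced once by $\gamma/a-p$ and $n/b-p$ respectively. By \eqref{frenet} we have $n\times n'=k\gamma$, while $\gamma\times\gamma'=n$. The formula for the area enclosed by a plane curve therefore gives
\[
2|P|=\int_\Gamma\frac b{a^2}\,d\ell,\qquad 2|P^\circ|=\int_\Gamma\frac{ka}{b^2}\,d\ell .
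\]
Integrating the first equation in \eqref{frenet}, we also have $\int_\Gamma a\,d\ell=\int_\Gamma kb\,d\ell$. Now
\[
k^2=\frac b{a^2}\cdot\frac{ka}{b^2}\cdot a\cdot kb,
\]
so H\"older's inequality with four equal exponents and \eqref{santalo} yield
\[
\Big(\int_\Gamma\sqrt k\,d\ell\Big)^4\le4|P|\,|P^\circ|\Big(\int_\Gamma kb\,d\ell\Big)^2\le4\pi^2\Big(\int_\Gamma kb\,d\ell\Big)^2 .\qedhere
\]
\end{proof}

\begin{theorem}\label{T:over}
Let $D\subset S^2$ be bounded by a smooth simple closed curve. If \eqref{eig}--\eqref{over} has a solution for some $\lambda>0$, then $D$ is a spherical cap.
\end{theorem}

\begin{proof}
We have $k>0$ by Hopf's lemma. With $p$ as in Lemma~\ref{L:BS},
\begin{align*}
\Big(\int_\Gamma|\nabla u|\,d\ell\Big)^2=\Big(\int_\Gamma\sqrt k\,d\ell\Big)^2&\le2\pi\int_\Gamma k\langle n,p\rangle\,d\ell\\
&=2\pi\int_\Gamma|\nabla u|^2\langle n,p\rangle\,d\ell\le\Big(\int_\Gamma|\nabla u|\,d\ell\Big)^2 .
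\end{align*}
Hence equality holds in Lemma~\ref{L:PR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cone}]
By Section~\ref{S:eig} and Theorem~\ref{T:over}, $D$ is a cap, with centre $e$ say. Its first eigenfunction $u$ is rotationally symmetric and has eigenvalue $3/4$, so it is a multiple of $U(\angle(x,e))$. Therefore the cap has radius $\theta_0$ and $k=\cot\alpha_T$. Finally \eqref{over} shows that $\phi=\pm\phi_e$ in $G$.
\end{proof}

\section{Degenerate points}\label{S:deg}

We return to weak solutions and show that the free surface is regular wherever the potential is small compared with $r^{1/2}$. As in \cite{FJ}, the mechanism is that a nearly flat surface improves the decay of the field.

\begin{proposition}\label{P:eps}
There is $\eps_0=\eps_0(L)>0$ with the following property. Let $(f,\phi)$ be a weak solution in $Z_1$ with $f(0)=0$, $m(0,1)\le\eps_0$ and $|g|\le\eps_0$. Then $f\in W^{2,p}(B'_{1/8})$ for all $p<\infty$, and for all $\beta\in(0,1)$
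\[
\|f\|_{C^{1,\beta}(B'_{1/8})}+\|\phi\|_{C^{1,\beta}(G\cap Z_{1/8})}\le C(L,\beta).
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that there are $\tau\in(0,1)$ and $\eps_1>0$ such that
\begin{equation}\label{decay}
m(0,1)\le\eps_1,\quad|g|\le\eps_1\qquad\Longrightarrow\qquad m(0,\tau)\le\tau^{3/4}m(0,1).
\end{equation}
An $L$-Lipschitz weak solution of the minimal surface equation in $B_1'$ which vanishes at $0$ is smooth, with $C^2(B'_{1/2})$-norm at most $C$. By the boundary gradient estimate, any potential for such a graph with $m(0,1)\le1$ satisfies $m(0,r)\le C_1r$, where $C_1=C_1(L)$. Fix $\tau$ with $C_1\tau<\tau^{3/4}$.

Suppose that \eqref{decay} fails for solutions $(f_j,\phi_j)$ with $\eps_1=1/j$. By Lemma~\ref{L:compact}, a subsequence of the $f_j$ converges to a solution $f$ of the minimal surface equation. By equicontinuity, a further subsequence of $\phi_j/\sup_{Z_1}|\phi_j|$ converges locally uniformly to a potential for $f$. This potential has $m(0,1)\le1$ and $m(0,\tau)\ge\tau^{3/4}$, a contradiction.

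\emph{Step 2.} Put $\eps_0=\eps_1/2$. For $x\in\Sigma\cap Z_{1/2}$ apply \eqref{decay} to the rescalings \eqref{scaling} centred at $x$, with $r=\tau^i/2$ and $i=0,1,\dots$ in turn. The smallness hypotheses persist because $3/4>1/2$. We obtain $m(x,r)\le Cr^{3/4}$ for $r\le1/2$, and \eqref{qbound} gives
\begin{equation}\label{morrey}
\int_{B_r'(x')}|q^2-g|\le Cr^{3/2}\qquad\text{for }x'\in B'_{1/2},\ r\le\tfrac14 .
\end{equation}

\emph{Step 3.} Modify $A(p)$ for $|p|>L$ so that it becomes the gradient of a smooth uniformly convex function with bounded Hessian. Let $h$ solve $\dv A(\nabla h)=0$ in $B'_r(x')$, with $h=f$ on the boundary. The maximum principle gives $|f-h|\le2Lr$. Testing the difference of the two equations with $f-h$ and using \eqref{morrey}, we get
\[
\int_{B_r'(x')}|\nabla f-\nabla h|^2\le Cr^{5/2}.
\]
The derivatives of $h$ solve a uniformly elliptic linear equation, so they obey the De Giorgi--Nash estimate with some exponent $\beta_1=\beta_1(L)>0$. Consequently $E(\rho)=\min_{p}\int_{B'_\rho(x')}|\nabla f-p|^2$ satisfies
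\[
E(\rho)\le C(\rho/r)^{2+2\beta_1}E(r)+Cr^{5/2}\qquad\text{for }\rho\le r\le\tfrac14 .
\]
Campanato's iteration bounds $f$ in $C^{1,\beta_0}(B'_{1/2})$ for $\beta_0<\min(\beta_1,1/4)$.

It follows from \cite[Corollary 8.36]{GT} that $\nabla\phi$ is bounded in $G\cap Z_{1/3}$. Thus the right-hand side of \eqref{weak} is bounded in $B'_{1/3}$. Difference quotients give $f\in W^{2,2}_{\loc}$ there, and \eqref{weak} becomes an equation in non-divergence form with H\"older coefficients. Hence $f$ is bounded in $W^{2,p}(B'_{1/4})$ for each $p<\infty$. Another application of \cite[Corollary 8.36]{GT} gives the estimate for $\phi$.
\end{proof}

At a singular point the potential has a sign and grows exactly like $r^{1/2}$.

\begin{lemma}\label{L:growth}
Let $0\in S$. After replacing $\phi$ by $-\phi$ if necessary, we have for all small $r$
\[
\phi\ge0\ \text{ in }Z_r,\qquad \eps_0r^{1/2}\le m(0,r)\le C_0r^{1/2},\qquad \int_{B'_{2r}}q^2\ge\frac r{C_0},
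\]
where $C_0=C_0(L)$.
\end{lemma}

\begin{proof}
The lower bound for $m$ is Proposition~\ref{P:eps} applied to $(f_r,\phi_r)$.

Suppose that $\phi$ takes both signs in every $Z_r$, and put $m_\pm(r)=\sup_{Z_r}\phi^\pm$. The functions $\phi^\pm$ are continuous and subharmonic, their product is zero, and they vanish at $0$. The Alt--Caffarelli--Friedman formula (\cite{ACF}, \cite[Chapter 12]{CS}) then says that $r^{-4}I_+(r)I_-(r)$ is finite and non-decreasing, where $I_\pm(r)=\int_{B_r}|\nabla\phi^\pm|^2|x|^{-1}dx$. Since $\phi^\pm$ vanish on a fixed proportion of $B_r$, the mean value and Poincar\'e inequalities give $\sup_{B_{r/2}}(\phi^\pm)^2\le CI_\pm(r)$. Hence
\begin{equation}\label{acf}
m_+(r)\,m_-(r)=O(r^2).
\end{equation}
Write $\phi=\psi_+-\psi_-$, where $\psi_\pm$ is harmonic in $G\cap Z_{2r}$ with boundary values $\phi^\pm$. Both functions are positive and vanish on $\Sigma$. By the boundary Harnack principle \cite[Chapter 11]{CS}, the supremum of $\psi_+/\psi_-$ over $G\cap Z_r$ is at most $C$ times its infimum. This set is connected, so $\phi$ has a zero in it, and there the quotient is $1$. Therefore $m(0,r)\le C\min(m_+(2r),m_-(2r))$, which is $O(r)$ by \eqref{acf}. This contradicts the lower bound. So we may assume that $\phi\ge0$ near $0$.

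Let now $h$ be harmonic in the whole cylinder $Z_{2r}$, with boundary values $\phi$. Then $h-\phi\ge0$ is the Green potential of the measure $q\,dS$. The point $y=-Lre_3$ lies in $F\cap Z_r$, at distance at least $r/2$ from $\Sigma$, and $\phi(y)=0$. By Harnack's inequality,
\[
m(0,r)\le Ch(y)\le\frac Cr\int_{B'_{2r}}q\le C\Big(\int_{B'_{2r}}q^2\Big)^{1/2}.
\]
This gives the lower bound for the integral. Finally, testing \eqref{weak} with a cut-off function shows that $\int_{B'_{2r}}q^2\le C(r+r^2\|g\|_\infty)$, which gives the upper bound for $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}\,(1)]
The set $S$ is relatively closed by definition. As $q^2\in L^1_{\loc}$, the points $x'$ with $\limsup_{r\to0}r^{-1}\int_{B'_r(x')}q^2>0$ form an $\mathcal H^1$-null set \cite[Section 2.4.3]{EG}. So $\mathcal H^1(S)=0$ by Lemma~\ref{L:growth}.

At $x\in\Sigma\setminus S$ we have $m(x,r)=O(r)$, and Proposition~\ref{P:eps} gives $C^{1,\beta}$ regularity for every $\beta<1$. In the case of \eqref{ehd}, suppose that $f$ is locally $C^{i,\beta}$ with $i\ge1$. Schauder theory for the Dirichlet and Neumann problems shows that $\phi$ and $V$ are $C^{i,\beta}$ up to $\Sigma$. Then $q^2-g$ is $C^{i-1,\beta}$, and $f$ is $C^{i+1,\beta}$ by \eqref{weak}. Smoothness follows by induction.
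\end{proof}

\section{Blow-up limits}\label{S:blow}

Let $\mathcal G$ be the class of weak solutions in $\R^3$ with $g=0$, $f(0)=0$, $\phi\ge0$ and
\[
\eps_0r^{1/2}\le m(0,r)\le C_0r^{1/2}\qquad\text{for all }r>0 .
\]
This class is invariant under \eqref{scaling}, and it is compact by Lemma~\ref{L:compact}. If $0$ is a singular point of a weak solution, with the sign of $\phi$ chosen as in Lemma~\ref{L:growth}, then every sequence $r_j\to0$ has a subsequence along which $(f_{r_j},\phi_{r_j})$ converges to an element of $\mathcal G$. We call such elements \emph{blow-up limits}.

\begin{lemma}\label{L:star}
Let $(f,\phi)\in\mathcal G$, and suppose that $f-\langle x',\nabla f\rangle$ is non-negative almost everywhere, or non-positive almost everywhere. Then $(f,\phi)$ is a Taylor solution.
\end{lemma}

\begin{proof}
Suppose first that $f$ is homogeneous of degree one. Expand $\phi(r\,\cdot)$ in Dirichlet eigenfunctions of $G\cap S^2$. Each coefficient solves an Euler equation, so it is a linear combination of two distinct powers of $r$. Being $O(r^{1/2})$ both at $0$ and at $\infty$, it is a multiple of $r^{1/2}$. Thus $\phi$ is homogeneous. The singular set is invariant under dilations and has zero $\mathcal H^1$-measure, so it is contained in $\{0\}$. By Theorem~\ref{T:main}\,(1), $\Sigma\cap S^2$ is then a smooth simple closed curve, and Theorem~\ref{T:cone} applies.

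In general, the hypothesis says that $f_r$ is monotone in $r$. Hence $f_r$ has limits as $r\to0$ and as $r\to\infty$. They are homogeneous of degree one, and $f$ lies between them. By the compactness of $\mathcal G$ and the first case, both limits describe Taylor cones with vertex $0$. One of these fluid cones contains the other, and they have the same angle, so they coincide. Therefore $f$ itself is homogeneous.
\end{proof}

\begin{proposition}\label{P:blow}
Let $0\in S$ satisfy \eqref{onesided}. Then every blow-up limit is a Taylor solution. On compact subsets of $\R^3\setminus\{0\}$ the rescaled free surfaces converge in $C^{1,\beta}$, and the rescaled potentials are eventually bounded in $C^{1,\beta}$ up to these surfaces, for every $\beta<1$. Moreover $0$ is an isolated point of $S$.
\end{proposition}

\begin{proof}
On a graph, $\langle x,\nu\rangle\,dS=(f-\langle x',\nabla f\rangle)\,dx'$. So \eqref{onesided} means that $(f_r-\langle x',\nabla f_r\rangle)^\pm\to0$ in $L^1_{\loc}$, and Lemma~\ref{L:star} applies to every blow-up limit.

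Let $\phi_{r_j}\to\phi_e^+$ along such a blow-up sequence, and let $E\subset\R^3\setminus\{0\}$ be compact. Since $\phi_e^+$ is Lipschitz near $E$, there is $\rho>0$ such that $\sup_{Z_\rho(x)}\phi_{r_j}\le\eps_0\rho^{1/2}$ for all $x\in E\cap r_j^{-1}\Sigma$ and all large $j$. Proposition~\ref{P:eps} gives uniform $C^{1,\beta}$ bounds for every $\beta<1$, and hence the asserted convergence. If there were singular points $x^j\ne0$ tending to $0$, the choice $r_j=|x^j|$, $E=S^2$ would give a contradiction along a subsequence.
\end{proof}

\begin{remark}\label{R:onesided}
Suppose that all blow-up limits at $0\in S$ are cones, as is the case when $\Sigma$ has a tangent cone. Then the strong convergence in Lemma~\ref{L:compact} gives \eqref{onesided} with both signs. If $F$ or $G$ is star-shaped with respect to $0$, then $\langle x,\nu\rangle$ has a sign. If every point of $\Sigma$ is touched from the gas side by a ball of radius $\rho$, then $\langle x,\nu\rangle\ge-|x|^2/(2\rho)$. So \eqref{onesided} holds in these cases too.
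\end{remark}

\section{Convergence to Taylor cones}\label{S:conv}

It remains to exclude a slow rotation of the axis and to prove \eqref{rate}. In this section
\[
c=\cot\alpha_T<1,\qquad s=\sin\alpha_T>1/\sqrt2,
\]
and constants $C$ are absolute. We write $\phi_T=\phi_{e_3}$ and $f_T(x')=-c|x'|$, and we let $\Sigma_T$ and $G_T$ be the corresponding free surface and gas region.

We begin with the linearised problem. Displace $\Sigma_T$ by $\psi\nu$ and perturb $\phi_T$ by a harmonic function $w$. The Dirichlet condition linearises to $w=-|\nabla\phi_T|\psi$. One principal curvature of the cone is zero, so the variation of $\kappa$ is $-\Delta_{\Sigma_T}\psi-\kappa^2\psi$. The variation of $|\nabla\phi|^2$ is $2|\nabla\phi_T|\D_\nu w-2\kappa|\nabla\phi_T|^2\psi$. Tangential displacements do not contribute to the equation, because $|\nabla\phi_T|^2-\kappa$ vanishes on $\Sigma_T$. We arrive at
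\begin{equation}\label{lin}
\begin{aligned}
&\Delta w=0\ \text{ in }G_T,\\
&w=-|\nabla\phi_T|\psi,\qquad-\Delta_{\Sigma_T}\psi+\kappa^2\psi=2|\nabla\phi_T|\,\D_\nu w\quad\text{on }\Sigma_T\setminus\{0\}.
\end{aligned}
\end{equation}
Translations give the solutions $\D_i\phi_T$. Rotations give the solutions $w_\zeta$, $\zeta\perp e_3$, where $w_\zeta$ is the derivative of $e\mapsto\phi_e$ at $e_3$ in the direction $\zeta$.

\begin{lemma}\label{L:lin}
Let $w\in C^1(\overline{G_T}\setminus\{0\})$ solve \eqref{lin}, the last equation holding in distributions. Suppose that $|w|+|x||\nabla w|$ is bounded by a multiple of $|x|^{1/2}(1+|\log|x||)$. Then $w=w_\zeta$ for some $\zeta$.
\end{lemma}

\begin{proof}
In spherical coordinates write $w=r^{1/2}v(t,\theta,\vartheta)$, with $t=\log r$. Then \eqref{lin} reads
\begin{equation}\label{linv}
\begin{aligned}
\big((\D_t+1)^2-\tfrac14+\Delta_{S^2}\big)v&=0&&\text{for }\theta<\theta_0,\\
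\big(c^2-(\D_t+1)^2-s^{-2}\D_\vartheta^2\big)v&=2c\,\D_\theta v&&\text{for }\theta=\theta_0 .
\end{aligned}
\end{equation}
For an integer $l$ and a complex number $\mu$, let $y_\mu$ be the solution of
\begin{equation}\label{ode}
\sin\theta\,(\sin\theta\,y')'=\big(l^2+(\tfrac14-\mu)\sin^2\theta\big)y
\end{equation}
with $y_\mu\sim\theta^{|l|}$ at $0$. It is entire in $\mu$. Put
\[
N_l(\mu)=2c\,y_\mu'(\theta_0)-\big(c^2+l^2/s^2-\mu\big)y_\mu(\theta_0).
\]
Then $e^{(z-1)t}e^{il\vartheta}y_{z^2}(\theta)$ solves \eqref{linv} exactly when $N_l(z^2)=0$.

\emph{Claim.} On the parabola $\mu=(1+i\xi)^2$, $\xi\in\R$, the function $N_l$ has no zeros if $|l|\ne1$. If $|l|=1$, its only zero there is $\mu=1$, and this zero is simple.

To prove the claim, consider the Hermitian forms given by
\begin{align*}
\mathsf a(y)&=2c\int_0^{\theta_0}\Big(|y'|^2+\Big(\frac{l^2}{\sin^2\theta}+\frac14\Big)|y|^2\Big)\sin\theta\,d\theta-s\Big(c^2+\frac{l^2}{s^2}\Big)|y(\theta_0)|^2,\\
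\mathsf b(y)&=2c\int_0^{\theta_0}|y|^2\sin\theta\,d\theta-s\,|y(\theta_0)|^2 .
\end{align*}
Integration by parts gives, for every $y$ of finite energy,
\begin{equation}\label{forms}
\mathsf a(y_\mu,y)-\mu\,\mathsf b(y_\mu,y)=s\,N_l(\mu)\,\overline{y(\theta_0)} .
\end{equation}
At a non-real zero $\mu$ of $N_l$ it follows that $\mathsf a(y_\mu)=\mathsf b(y_\mu)=0$. The same is true if $\mu=1$ is a multiple zero. Indeed, \eqref{forms} then gives $(1-\mu)\mathsf b(y_\mu,y_1)=sN_l(\mu)y_1(\theta_0)=O(|\mu-1|^2)$, and $\mathsf a(y_1)=\mathsf b(y_1)$.

Let $|l|\le1$. The solutions $\D_3\phi_T$ and $\D_1\phi_T$ show that $N_l(0)=0$ and $y_0(\theta_0)\ne0$. By \eqref{forms}, $y_0$ lies in the kernel of $\mathsf a$. For $\mu\ne0$ write $y_\mu$ as a multiple of $y_0$ plus a function $\tilde y$ vanishing at $\theta_0$. Then $\tilde y\not\equiv0$ by \eqref{ode}, so $\mathsf a(y_\mu)=\mathsf a(\tilde y)>0$. This excludes non-real zeros, as well as a multiple zero at $1$. The rotations show that $N_{\pm1}(1)=0$. For $l=0$, the function $y_1$ is a multiple of $U$, so $N_0(1)=2c\,y_1'(\theta_0)\ne0$.

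Let $|l|\ge2$. In the variable $\sigma=\log\tan(\theta/2)\in(-\infty,\sigma_0]$, the left-hand side of \eqref{ode} is $y_{\sigma\sigma}$. On the parabola $\operatorname{Re}\mu\le1$, so $Y=|y_\mu|$ satisfies $Y_{\sigma\sigma}\ge(l^2-\frac34)Y\ge\frac94Y$. The maximum principle gives $Y(\sigma)\le Y(\sigma_0)e^{3(\sigma-\sigma_0)/2}$. Since $\sin\theta\,d\theta\le d\sigma$,
\[
\mathsf b(y_\mu)\le\big(\tfrac23c-s\big)|y_\mu(\theta_0)|^2<0,
\]
which excludes non-real zeros. For $\mu=1$, the function $y=y_1$ is positive and $y_{\sigma\sigma}\le l^2y$. Thus $e^{|l|\sigma}(y_\sigma-|l|y)$ is non-increasing and tends to $0$ at $-\infty$. Hence $y'(\theta_0)\le|l|\,y(\theta_0)/s$, and
\[
N_l(1)\le\big(1-(|l|/s-c)^2\big)y(\theta_0)<0 .
\]
This proves the claim.

Let $v_l(t)$ be the $l$-th Fourier coefficient of $v(t,\theta_0,\cdot)$. It grows at most linearly, so it has a distributional Fourier transform $\hat v_l$. For $\chi\in C_0^\infty(\R)$, the function
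\[
e^{-il\vartheta}\int\chi(\xi)\,e^{-i\xi t}\,y_{(1+i\xi)^2}(\theta)\,d\xi
\]
is smooth, decays rapidly in $t$, and solves the adjoint of the first equation in \eqref{linv}. Apply Green's formula to this function and $v$, and insert the second equation in \eqref{linv}. The result is $N_l((1+i\xi)^2)\,\hat v_l=0$. By the claim, $v_l=0$ for $|l|\ne1$, and $v_{\pm1}$ are constant. So for a suitable $\zeta$, the function $w-w_\zeta$ vanishes on $\Sigma_T$. By \eqref{lin} its normal derivative vanishes too, and $w=w_\zeta$ by unique continuation.
\end{proof}

Now let $0\in S$ satisfy \eqref{onesided}, with $\phi\ge0$ near $0$. Put $G_r=r^{-1}G$ and $\mathcal A=\{\frac12\le|x|\le2\}$, and define
\[
d(r,e)=\sup_{G_r\cap\mathcal A}\big(|\phi_r-\phi_e|+|\nabla\phi_r-\nabla\phi_e|\big)\in[0,\infty].
\]
Here $\phi_e$ is the function \eqref{taylorsol}, which is harmonic off the ray through $-e$. As $d(r,\cdot)$ is lower semicontinuous, it attains its minimum $d(r)$ at some $e(r)\in S^2$. We need two elementary estimates:
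\begin{align}
|e-e'|&\le C\big(d(r,e)+d(\rho,e')\big)&&\text{if }e\in G_r\text{ and }r/2\le\rho\le r,\label{axis1}\\
d(r,e')&\le d(r,e)+C|e-e'|&&\text{if }d(r,e)+|e-e'|\le1/C .\label{axis2}
\end{align}
For \eqref{axis1}, note that $|U'(\theta)|\ge\theta/C$ on $(0,\pi)$. So at the point $e$ the spherical gradient of $\phi_e$ vanishes, while that of $\phi_{e'}$ has length at least $|e-e'|/C$. For \eqref{axis2}, note that $\phi_e\ge-d(r,e)$ on $G_r\cap\mathcal A$, so this set stays away from the singular ray.

If a blow-up sequence converges to the Taylor solution with axis $e$, then $d(r_j,e)\to0$ by Proposition~\ref{P:blow}, and $e(r_j)\to e$ by \eqref{axis1}. Consequently $d(r)\to0$ as $r\to0$, and $e(r)\in G_r$ for small $r$. Also, on any fixed annulus, the $C^{1,1/2}$-distance between $\D G_r$ and the Taylor cone with axis $e(r)$ tends to zero. Let $\omega(r)=\sup_{\rho\le r}d(\rho)$.

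\begin{lemma}\label{L:decay}
There is an absolute constant $\Lambda>1$ such that, for each solution as above,
\[
d(r)\le\tfrac12\,\omega(\Lambda r)+r^{1/2}\qquad\text{for all sufficiently small }r .
\]
\end{lemma}

\begin{proof}
Otherwise, for every integer $j\ge2$ there is a solution for which the inequality with $\Lambda=j$ fails at arbitrarily small radii. Choose such a radius $r_j$ and put $d_j=d(r_j)$. Rescale by $r_j$, rotate $e(r_j)$ to $e_3$, and denote the resulting objects by $\phi_j$, $G_j$, $g_j$. We have
\begin{equation}\label{contra}
d_j>r_j^{1/2},\qquad d(\rho)\le2d_j\quad\text{for }\rho\le jr_j .
\end{equation}
By taking $r_j$ small enough we can arrange the following: $d_j\to0$; $\|g_j\|_\infty/d_j\to0$; $e(\rho)\in G_\rho$ for $\rho\le jr_j$; and on each annulus $\D G_j$ is eventually the graph of a function $f_j$, with $f_j\to f_T$ in $C^{1,1/2}_{\loc}(\R^2\setminus\{0\})$. These graphs are $W^{2,p}$, so the boundary condition holds almost everywhere, and \eqref{weak} remains valid after the rotation. Set
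\[
w_j=\frac{\phi_j-\phi_T}{d_j},\qquad h_j=\frac{f_j-f_T}{d_j}.
\]

Fix $t>0$. Applying \eqref{axis1} along a dyadic chain of radii and using \eqref{contra}, we get $|e(tr_j)-e(r_j)|\le C(1+|\log t|)d_j$ for large $j$. By \eqref{axis2}, on each compact subset of $\R^3\setminus\{0\}$ and for large $j$,
\begin{equation}\label{wj}
|w_j|+|x||\nabla w_j|\le C|x|^{1/2}(1+|\log|x||)\qquad\text{in }G_j .
\end{equation}

All bounds in the rest of the proof are local, away from the origin. Since $\phi_j$ vanishes on the graph of $f_j$,
\begin{equation}\label{bv}
w_j(x',f_j)=-h_j\int_0^1\D_3\phi_T(x',f_T+\tau d_jh_j)\,d\tau .
\end{equation}
As $\D_3\phi_T>0$ near $\Sigma_T$, \eqref{wj} and \eqref{bv} bound $h_j$. It follows that
\[
\nabla\phi_j(x',f_j)-\nabla\phi_T(x',f_T)=O(d_j).
\]
These two gradients determine the slopes of the two graphs, as well as $q_j$ and $q_T$. Hence $\nabla h_j$ and $(q_j^2-q_T^2)/d_j$ are bounded. Subtracting the equations \eqref{weak}, we find
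\begin{equation}\label{diff}
-\dv(M_j\nabla h_j)=\frac{q_j^2-q_T^2-g_j}{d_j},\qquad M_j=\int_0^1DA(\nabla f_T+\tau d_j\nabla h_j)\,d\tau .
\end{equation}
The matrices $M_j$ are uniformly elliptic and bounded in $C^{0,1/2}$. So $h_j$ is bounded in $C^{1,1/2}$ by \cite[Theorem 8.32]{GT}. By \eqref{bv} and \cite[Corollary 8.36]{GT}, the harmonic functions $w_j$ are then bounded in $C^{1,1/2}$ up to $\D G_j$.

Along a subsequence, $h_j\to h$ and $w_j\to w$ with their first derivatives, locally uniformly up to the boundary. The limits of \eqref{bv} and \eqref{diff} are $w=-h\,\D_3\phi_T$ and
\[
-\dv\big(DA(\nabla f_T)\nabla h\big)=2\langle\nabla\phi_T,\nabla w+h\,\D_3\nabla\phi_T\rangle\qquad\text{on }\Sigma_T .
\]
This is the linearisation for the displacement $he_3$, that is, \eqref{lin} with $\psi=h\nu_3$. By \eqref{wj} and Lemma~\ref{L:lin}, $w=w_\zeta$ for some $\zeta$. Let $e_j'=(e_3+d_j\zeta)/|e_3+d_j\zeta|$. Then $\phi_j-\phi_{e_j'}$ and its gradient are $o(d_j)$ on $G_j\cap\mathcal A$. This contradicts the minimality of $d_j$.
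\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}\,(2)]
The singular point is isolated by Proposition~\ref{P:blow}. Lemma~\ref{L:decay} gives $\omega(r)\le\frac12\omega(\Lambda r)+r^{1/2}$ for small $r$. Fix $\delta\in(0,\frac12)$ with $\Lambda^\delta<2$. Iteration yields $d(r)\le\omega(r)=O(r^\delta)$. By \eqref{axis1}, $e(r)$ converges to a unit vector $e$, and $|e(r)-e|=O(r^\delta)$. By \eqref{axis2}, $d(r,e)=O(r^\delta)$, which is \eqref{rate}. The statements on $\Sigma$ follow because $\phi=0$ there and $U'(\theta_0)^2=\cot\alpha_T\ne0$.
\end{proof}

\section{Convex fluid regions and surfaces of small slope}

\begin{proof}[Proof of Corollary~\ref{C:convex}]
A convex surface is locally a Lipschitz graph. A $W^{1,2}$ harmonic function in a convex domain, with zero Neumann data on an open part of the boundary, has locally bounded gradient up to that part \cite{BL}. So the boundedness of $\nabla V$ in Definition~\ref{D:weak} is automatic. By convexity $\langle x-x^0,\nu\rangle\ge0$ for every $x^0\in\D F$. Hence Theorem~\ref{T:main} applies at every singular point.

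At a singular point $x^0$ with axis $e$, the outer unit normals of $F$ form a cap with centre $e$ and radius $90^\circ-\alpha_T>40^\circ$. If $p$ is interior to this cap, then $x^0$ is the only point of $\overline F$ at which $\langle\cdot,p\rangle$ is maximal. So the open caps belonging to different singular points are disjoint, and their centres are more than $80^\circ$ apart. By a theorem of Sch\"utte and van der Waerden \cite{SW}, among any seven points of $S^2$ there are two at distance less than $78^\circ$. Thus there are at most six singular points.
\end{proof}

\begin{corollary}\label{C:slope}
If the Lipschitz constant of $f$ is less than $\cot\alpha_T\approx0.860$, then a weak solution has no singular points. The Taylor solution shows that this constant is sharp.
\end{corollary}

\begin{proof}
Let $0\in\Sigma$. Then $G\subset\{\angle(x,e_3)<\theta_1\}$ for some $\theta_1<\theta_0$. Choose $\theta_2\in(\theta_1,\theta_0)$. The positive homogeneous harmonic function in $\{\angle(x,e_3)<\theta_2\}$ which vanishes on the boundary has degree greater than $1/2$. By the maximum principle, a multiple of it dominates $|\phi|$ near $0$. Hence $m(0,r)=o(r^{1/2})$, and $0\notin S$ by Lemma~\ref{L:growth}.
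\end{proof}

\end{document}
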